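\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\L}{\mathcal L}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Meridian lengths of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the meridian of a hyperbolic alternating knot with $c$ crossings has length at most $2\cos(\pi/c)$ on the maximal cusp. This proves the conjecture of Adams, Colestock, Fowler, Gillam and Katerman that the length is bounded by $2$, and the constant $2$ is sharp. The proof is a maximum principle for the horoballs attached to the arcs of an alternating diagram. It also applies to links in $S^3$ and in thickened surfaces. For biperiodic alternating links, the bound $2$ is attained exactly by the square weave and the triaxial link. A version of the principle for trees restricts the boundary of any embedded totally geodesic surface in an alternating knot complement. We deduce that no alternating knot complement decomposes into ideal right-angled polyhedra, which is the alternating case of a conjecture of Champanerkar, Kofman and Purcell.
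\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Menasco proved that a nonsplit prime alternating link is hyperbolic unless it is a $(2,q)$--torus link \cite{menasco}. Since then, a central aim has been to read the geometry of the complement from the diagram. The diagram determines the volume, and for knots the cusp area, up to bounded factors \cite{lackenby:volume, LP}. Exact information is mostly confined to special families. Among these are the Archimedean links of Aitchison and Reeves \cite{AiRe} and the semi-regular biperiodic links of Champanerkar, Kofman and Purcell \cite{CKP}, whose hyperbolic structures come from Euclidean tilings. Two semi-regular links, the square weave and the triaxial link, are distinguished in \cite{CKP} by their right-angled geometry.

A basic invariant of a hyperbolic knot is the length of its meridian on the maximal cusp. This length is at most $6$ \cite{agol, lackenby:surgery}, and it can be arbitrarily close to $4$ \cite{purcell}. Adams, Colestock, Fowler, Gillam and Katerman \cite{ACFGK} proved that it is at most $3-6/c$ for an alternating knot with $c$ crossings, and they conjectured that the true bound for alternating knots is $2$. Their argument compares the boundary lengths of the checkerboard surfaces with their areas. Burton and Kalfagianni extended this method to adequate knots \cite{BK}; see \cite{FKP} for a survey. The bound $2$ is known for two-bridge knots \cite{adams:twogen}. To our knowledge, $3-6/c$ has remained the best bound for alternating knots in general.

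In this paper we prove the conjecture. The meridian length of a hyperbolic alternating knot is at most $2\cos(\pi/c)$, and its supremum over all such knots is exactly $2$. For a link, the same upper bound holds on some component for every choice of disjoint cusps. See Theorem~\ref{Thm:main}.

The idea is short enough to give here. Each arc of a knot diagram, running from one undercrossing to the next, determines a horoball in $\HH^3$. Fix a point $p$, and take the arc whose horoball is farthest from $p$. Since the diagram is alternating, this arc passes over a crossing. Normalize so that its horoball is the region above height one and $p$ lies over the origin. The two arcs that end at the crossing have horoballs of diameter at most one that are no farther from $p$. This forces their centers into the open unit disk. These centers differ by the meridian, so the meridian is shorter than $2$.

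This maximum principle has several further consequences:

\subsubsection*{Systoles.}
Adams and Reid used short meridians to bound systoles of link complements \cite{AdamsReid}. In the same way, we find a closed geodesic of length less than $3.06$ in every hyperbolic alternating link complement. See Corollary~\ref{Cor:systole}.

\subsubsection*{Biperiodic links.}
For alternating links in the thickened torus, the bound $2$ still holds, but now it can be attained. The extremal links are exactly the two singled out in \cite{CKP}. We prove this among all biperiodic alternating links, with no assumption of semi-regularity. In higher genus we obtain the bound $2\sqrt2$. See Theorems~\ref{Thm:torus} and~\ref{Thm:genus}.

\subsubsection*{Totally geodesic surfaces.}
Menasco and Reid showed that alternating link complements contain no closed embedded totally geodesic surfaces \cite{MR}. We treat surfaces with cusps. In an alternating knot complement, the boundary of such a surface consists either of meridians or of a single curve of integral slope. See Theorem~\ref{Thm:geodesic}.

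\subsubsection*{Right-angled knots.}
Champanerkar, Kofman and Purcell conjectured that no hyperbolic knot complement decomposes into ideal right-angled polyhedra \cite{CKP:right}. Gan showed that the two checkerboard polyhedra of an alternating knot never give such a decomposition \cite{gan}. We rule out every right-angled decomposition of an alternating knot complement. Our argument does not settle the conjecture for non-alternating knots. See Theorem~\ref{Thm:rightangled}.

\medskip

Several ingredients have precedents. Taking an extremal arc of an alternating diagram is a familiar device for Fox colorings, where each overarc carries the average of the two colors under it; see \cite{HK} for these colorings. Menasco's meridian lemma \cite{menasco} is a topological statement of the same kind. The description of parabolic elements by vectors in $\CC^2$ is used, for example, by Inoue and Kabaya \cite{IK}. The number that we attach to a crossing is determined by the crossing label of Thistlethwaite and Tsvietkova \cite{TT}.

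\subsection{Organization}

In Section~\ref{sec:arcs}, we attach horoballs and vectors to the arcs of a diagram and derive a linear relation at each crossing. Section~\ref{sec:sphere} proves the bound for links in $S^3$, and Section~\ref{sec:torus} treats thickened surfaces. Sections~\ref{sec:geodesic} and~\ref{sec:right} concern totally geodesic surfaces and right-angled polyhedra.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Arcs and horoballs}
\label{sec:arcs}

Let $I=(-1,1)$ and let $F$ be a closed orientable surface. If $F$ is a sphere, let $L$ be a link in $S^3$. Otherwise, let $L$ be a link in $F\times I$. Write $M$ for its complement.

Throughout, $L$ has an alternating diagram on $F$ with $c$ crossings and projection graph $G(L)$. We assume that the diagram is cellular, reduced and weakly prime, in the terminology of \cite{CKP}. That is:
\begin{enumerate}
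\item its faces are disks;
\item in the universal cover of $F$, the four faces at each crossing are distinct;
\item a contractible simple closed curve that meets the diagram transversely in two points bounds a disk containing no crossings.
\end{enumerate}
Every reduced alternating diagram of a hyperbolic link in $S^3$ has these properties \cite{menasco}.

We also assume that $M$ is hyperbolic, which is automatic when $F$ is not a sphere \cite{adams:thickened, HP}. The two ends of $F\times I$ are cusps if $F$ is a torus, and they are completed by totally geodesic boundary if $F$ has higher genus. We identify $\Gamma=\pi_1(M)$ with its image in ${\rm PSL}(2,\CC)$.

\begin{definition}
A \emph{choice of cusps} is a collection of horoball neighborhoods of the components of $L$ whose interiors are embedded, pairwise disjoint, and disjoint from any geodesic boundary. The \emph{meridian length} of a component is the Euclidean translation length of its meridian on the boundary of its neighborhood. For a knot in $S^3$ we use the maximal cusp.
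\end{definition}

Lift the diagram to the universal cover of $F$, with deck group $\Lambda=\pi_1(F)$. An \emph{arc} is a segment of the lifted diagram from one undercrossing to the next. Since the diagram is alternating, each arc passes over exactly one crossing. We use the same letter for the arc and for that crossing.

Let $a'$ and $a''$ be the two arcs that end at the crossing $a$. As crossings, they are the neighbors of $a$ along its understrand. Direct the two edges of the understrand away from $a$. Then every edge receives exactly one direction, the edges directed into $a$ lie on the arc $a$, and the boundary of every face is a directed cycle.

Orient $L$ and place the basepoint above the diagram. The region above the diagram identifies $\Lambda$ with a subgroup of $\Gamma$. Each arc $a$ has a Wirtinger meridian $\mu_a\in\Gamma$, and
\begin{equation}\label{eq:wirtinger}
\mu_{a''}=\mu_a^{\pm1}\,\mu_{a'}\,\mu_a^{\mp1},
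\qquad
\mu_{ga}=g\,\mu_a\,g^{-1}\quad(g\in\Lambda).
\end{equation}
The element $\mu_a$ is parabolic. Let $z_a$ be its fixed point. Given a choice of cusps, let $H_a$ be the horoball at $z_a$ and let $m_a$ be the corresponding meridian length. By \eqref{eq:wirtinger}, one of $\mu_a^{\pm1}$ takes $z_{a'}$ to $z_{a''}$.

\begin{lemma}\label{Lem:essential}
For every crossing $a$, the points $z_{a'}$ and $z_{a''}$ are different from $z_a$.
\end{lemma}

\begin{proof}
The vertical segment joining the two strands at $a$ has lifts joining $H_a$ to $H_{a'}$ and to $H_{a''}$. It lies in a checkerboard surface, where it is not boundary parallel because the diagram is reduced. The checkerboard surfaces are $\pi_1$--injective and boundary $\pi_1$--injective; see \cite{TT} for $S^3$ and \cite[Theorem~3.19]{HP} in general. Hence the segment is not homotopic into a cusp.
\end{proof}

\subsection{The linear relation at a crossing}

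For $v,u\in\CC^2$, set
\[
\langle v,u\rangle=v_1u_2-v_2u_1,
\qquad
T_v(u)=u+\langle v,u\rangle\, v.
\]
If $v=(s,0)$, then $T_v$ acts on $\CC$ by $z\mapsto z+s^2$. Also $gT_vg^{-1}=T_{gv}$ for $g\in{\rm SL}(2,\CC)$. So every parabolic element of ${\rm PSL}(2,\CC)$ is represented by $T_v$ for a nonzero vector $v$, unique up to sign, and its fixed point is $v_1/v_2$. For each arc $a$, choose a vector $v_a$ representing $\mu_a$.

\begin{definition}
The \emph{size} of the crossing $a$ is $x_a=|\langle v_a,v_{a'}\rangle|$.
\end{definition}

By \eqref{eq:wirtinger}, the size is unchanged if $a'$ is replaced by $a''$, and it is $\Lambda$--invariant. It is positive by Lemma~\ref{Lem:essential}.

\begin{lemma}\label{Lem:size}
For any choice of cusps, let $d_a\geq0$ be the distance from $H_a$ to $H_{a'}$. Then
\[
x_a^2=m_a\,m_{a'}\,e^{d_a}.
\]
In particular, $\min(m_a,m_{a'})\leq x_a$.
\end{lemma}

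\begin{proof}
Conjugate so that $v_a=(1,0)$ and $v_{a'}=(0,t)$, where $|t|=x_a$. Then
\begin{equation}\label{eq:matrices}
\mu_a=\begin{pmatrix}1&1\\0&1\end{pmatrix},
\qquad
\mu_{a'}=\begin{pmatrix}1&0\\-t^2&1\end{pmatrix}.
\end{equation}
The horoball $H_a$ lies above height $1/m_a$. The horoball $H_{a'}$ is centered at $0$ and has diameter $m_{a'}/x_a^2$. The ratio of these two numbers is $e^{d_a}$.
\end{proof}

In the next lemma, sums run over the vertices $a$ and the edges $ab$ of the finite graph $G(L)$.

\begin{lemma}\label{Lem:linear}
At each crossing there are signs $\epsilon',\epsilon''$ such that
\begin{equation}\label{eq:linear}
\langle v_a,v_{a'}\rangle\, v_a=\epsilon' v_{a'}+\epsilon'' v_{a''}.
\end{equation}
If $\ell$ is a linear functional on $\CC^2$ such that $r_a=|\ell(v_a)|$ is $\Lambda$--invariant, then
\begin{equation}\label{eq:energy}
\sum_a x_a\, r_a^2\;\leq\; 2\sum_a r_a^2-\frac12\sum_{ab}(r_a-r_b)^2.
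\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:wirtinger},
\[
\pm v_{a''}=T_{v_a}^{\pm1}(v_{a'})=v_{a'}\pm\langle v_a,v_{a'}\rangle\, v_a,
\]
which is \eqref{eq:linear}. Applying $\ell$ gives $x_ar_a\leq r_{a'}+r_{a''}$. Multiply by $r_a$ and sum over $a$. Each edge is directed away from exactly one of its ends, so the right side sums to $\sum_{ab}r_ar_b$. Since $G(L)$ is $4$--valent, this equals the right side of \eqref{eq:energy}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Alternating links in the 3--sphere}
\label{sec:sphere}

Our main result is the following.

\begin{theorem}\label{Thm:main}
Let $L$ be a hyperbolic link in $S^3$ with a reduced alternating diagram with $c$ crossings.
\begin{enumerate}
\item\label{Itm:size} Some crossing has size at most $2\cos(\pi/c)$.
\item\label{Itm:meridian} For every choice of cusps, some component of $L$ has meridian length at most $2\cos(\pi/c)$. In particular, every hyperbolic alternating knot has meridian length less than $2$.
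\item\label{Itm:sharp} There are hyperbolic alternating knots with meridian length arbitrarily close to $2$.
\end{enumerate}
\end{theorem}

The dependence on $c$ comes from comparing $G(L)$ with a doubled cycle.

\begin{lemma}\label{Lem:cycle}
Let $G$ be a $4$--valent graph with $c\geq3$ vertices, in which every edge cut has at least four edges. If $r$ is a nonnegative function on the vertices that vanishes somewhere, then
\[
\sum_{ab}(r_a-r_b)^2\;\geq\;4\bigl(1-\cos(\pi/c)\bigr)\sum_a r_a^2.
\]
\end{lemma}

\begin{proof}
Number the vertices so that $0=r_0\leq r_1\leq\dots\leq r_{c-1}$, and set $\delta_k=r_k-r_{k-1}$. An edge joining $i$ to $j>i$ contributes
\[
(\delta_{i+1}+\dots+\delta_j)^2\;\geq\;\sum_{i<k\leq j}\delta_k^2+2\sum_{i<k<j}\delta_k\delta_{k+1}.
\]
For $1\leq k\leq c-1$, at least four edges satisfy $i<k\leq j$. For $1\leq k\leq c-2$, let $n$ be the number of edges with $i<k<j$. The cuts just below and just above $k$ have total size at most $2n+4$ and at least $8$, so $n\geq2$. Therefore
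\begin{align*}
\sum_{ab}(r_a-r_b)^2
&\geq 4\sum_{k=1}^{c-1}\delta_k^2+4\sum_{k=1}^{c-2}\delta_k\delta_{k+1}\\
&=2\Bigl((r_1-r_0)^2+\sum_{k=1}^{c-2}(r_{k+1}-r_{k-1})^2+(r_{c-1}-r_{c-2})^2\Bigr).
\end{align*}
The expression in large parentheses is the sum of the squared consecutive differences of the sequence
\[
r_0,\ r_2,\ r_4,\ \dots,\ r_5,\ r_3,\ r_1,\ r_0.
\]
This sequence has $c$ steps and vanishes at both ends. The least Dirichlet eigenvalue of a path with $c$ edges is $2-2\cos(\pi/c)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
The graph $G(L)$ is connected and $4$--valent, so every edge cut has positive even size. A cut of size two would give a simple closed curve meeting the diagram twice, with crossings on both sides. Hence Lemma~\ref{Lem:cycle} applies to $G(L)$.

Fix an arc $o$ and set $r_a=|\langle v_o,v_a\rangle|$. Then $r_o=0$ and $r_{o'}=x_o>0$. Lemmas~\ref{Lem:linear} and~\ref{Lem:cycle} give
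\[
\sum_a x_a\,r_a^2\;\leq\;2\cos(\pi/c)\sum_a r_a^2.
\]
This proves part~\eqref{Itm:size}. Part~\eqref{Itm:meridian} follows by Lemma~\ref{Lem:size}.

For part~\eqref{Itm:sharp}, let $N$ be the complement of the Borromean rings. Its checkerboard polyhedra are two regular ideal octahedra \cite{thurston}. The octahedral tessellation of $\HH^3$ carries the Ford horoball packing of $\ZZ[i]$. In this packing, two horoballs are tangent if they are joined by an edge, and otherwise their distance is at least $\log2$. The vertex links are unit squares, and each meridian is a diagonal of length $\sqrt2$. Every edge joins two different components of the link. Thus the cusp of one component stays embedded when it is expanded by $\frac12\log2$, after which its meridian has length $2$.

Normalize this meridian to be $z\mapsto z+1$. Then every element of $\pi_1(N)$ that moves $\infty$ has lower left entry of modulus at least $2$.

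Dehn filling the other two components along the slope $1/k$ gives a two-bridge knot $K_k$, which is alternating. For large $k$ it is hyperbolic, and its group converges geometrically to $\pi_1(N)$ \cite{thurston}. In the same normalization, the meridian length of $K_k$ is the least modulus of a nonzero lower left entry in its group. This number is at least $1$ by Shimizu's lemma, and it is less than $2$ by part~\eqref{Itm:meridian}.

Choose an element $g_k$ attaining this minimum. The cusp lattices converge, so we may multiply $g_k$ on both sides by peripheral elements to make its entries uniformly bounded. Every limit of the $g_k$ lies in $\pi_1(N)$ and moves $\infty$. Hence the meridian lengths of $K_k$ tend to $2$.
\end{proof}

\begin{corollary}\label{Cor:systole}
The complement of a hyperbolic alternating link in $S^3$ contains a closed geodesic of length less than $2\operatorname{arccosh}(1+\sqrt2)=3.057\ldots$.
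\end{corollary}

\begin{proof}
Take a crossing with $x_a<2$. By \eqref{eq:matrices}, the elements $\mu_a\mu_{a'}^{\pm1}$ have traces $2\mp t^2$. So one of them has trace $2-\rho$, where $0<|\rho|<4$ and $\operatorname{Re}\rho\geq0$. This trace is not $\pm2$, and $\Gamma$ has no elliptic elements, so the element is loxodromic. Its translation length $\lambda$ satisfies
\[
4\cosh(\lambda/2)=|\rho|+|4-\rho|<4+4\sqrt2.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Biperiodic alternating links}
\label{sec:torus}

Now let $F$ be a torus, and let $\L$ be the biperiodic link that covers $L$. The \emph{square weave} and the \emph{triaxial link} are the biperiodic alternating links whose projection graphs are the square tiling and the trihexagonal tiling, respectively.

\begin{theorem}\label{Thm:torus}
Let $L$ be a link in $T^2\times I$ with a cellular, reduced, weakly prime alternating diagram.
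\begin{enumerate}
\item If $\L$ is neither the square weave nor the triaxial link, then some crossing has size less than $2$. Hence, for every choice of cusps, some meridian has length less than $2$.
\item If $\L$ is one of these two links, then every crossing has size $2$, and there is a choice of cusps in which every meridian has length $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put the cusp $T^2\times\{1\}$ at $\infty$, so that $\Lambda$ acts on $\CC$ by translations. The points $z_a$ belong to other cusps, so they are finite. Write $v_a=s_a(z_a,1)$ with $s_a\neq0$. Then $r_a=|s_a|$ is $\Lambda$--invariant.

To prove part (1), we assume that $x_a\geq2$ for all $a$ and identify the diagram.

\emph{Step 1: Edges have equal length and understrands are straight.}
By \eqref{eq:energy}, $r_a$ is a constant $r$, and $x_a=2$ for all $a$. Since $x_a=r^2|z_a-z_{a'}|$, the distance $|z_a-z_b|$ is the same positive number for all edges $ab$.

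The second coordinate of \eqref{eq:linear} expresses a number of modulus $2r$ as a sum of two numbers of modulus $r$. Thus
\[
\epsilon's_{a'}=\epsilon''s_{a''}=\tfrac12\langle v_a,v_{a'}\rangle\,s_a.
\]
The first coordinate now gives
\begin{equation}\label{eq:midpoint}
z_a=\tfrac12(z_{a'}+z_{a''}).
\end{equation}

\emph{Step 2: Faces are inscribed in circles.}
Fix a face $f$ of the lifted diagram. Join the basepoint to the region below the diagram by a vertical path through $f$. This identifies the fundamental group of the cusp $T^2\times\{-1\}$ with a subgroup of $\Gamma$. Its fixed point $b_f$ is different from $\infty$ and from every $z_a$.

By Lemma~\ref{Lem:size}, the crossings have the same sizes when the diagram is viewed from below. So Step~1 applies from below. It shows that $|w_1-b_fw_2|$ takes a single value on the vectors $w$ attached to the arcs seen from below.

Each edge of $f$ lies on one arc seen from above and on one arc seen from below. These two arcs have the same meridian, represented by a small loop around the edge based in $f$. Every vertex $a$ of $f$ is the head of an edge of $f$, and that edge lies on the arc $a$. Hence $r\,|z_a-b_f|$ is the same for all vertices $a$ of $f$. That is, these points $z_a$ lie on a circle centered at $b_f$.

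\emph{Step 3: Faces are regular polygons.}
Consider an edge directed from $e$ to $a$. The two faces $f$ and $f'$ that contain it continue to $a'$ and $a''$, respectively. If $z_e=z_{a'}$, then by \eqref{eq:midpoint} the points $z_e,z_a,z_{a''}$ are distinct and collinear. This contradicts Step~2 for $f'$. Similarly, $z_e\neq z_{a''}$.

So the directed boundary of a face $f$ traces equal chords of a circle and never backtracks. Each step is therefore a rotation about $b_f$ through one fixed angle $\psi_f$, with $0<|\psi_f|<\pi$. This is also the turning angle at each vertex. If $f$ has $n_f$ sides, then the path closes up after $n_f$ steps, so
\begin{equation}\label{eq:winding}
n_f\,|\psi_f|\geq2\pi.
\end{equation}

For adjacent faces $f$ and $f'$ as above, \eqref{eq:midpoint} gives $e^{i\psi_{f'}}=-e^{i\psi_f}$. Hence $|\psi_f|+|\psi_{f'}|=\pi$. The angles are $\Lambda$--invariant, and summing over the $2c$ edges of $G(L)$ gives
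\[
\sum_f n_f\,|\psi_f|=2\pi c.
\]
The diagram on the torus has exactly $c$ faces, so \eqref{eq:winding} is an equality for every face.

It follows that $1/n_f+1/n_{f'}=1/2$ for all adjacent faces. Either every face is a square, or triangles and hexagons alternate around every vertex. The projection graph of $\L$ is then the square tiling or the trihexagonal tiling. With Lemma~\ref{Lem:size}, this proves part (1).

For part (2), we use \cite[Theorem~3.5 and its proof]{CKP}. The complement is tiled by regular ideal octahedra for the square weave, and by regular ideal tetrahedra for the triaxial link. The points $z_a$ are the vertices of the Euclidean tiling, which we scale to have unit edges. The edges of that tiling, and the geodesics from $z_a$ to $\infty$, correspond to edges of the polyhedra.

Each of these tessellations of $\HH^3$ has an invariant horoball packing with a tangency along every edge. In this packing, each $H_a$ has diameter $1$ and $d_a=0$. Inversion in the unit sphere about $z_a$ takes $H_a$ to the region above height one, and it fixes $z_{a'}$ and $z_{a''}$. Therefore $m_a=|z_{a'}-z_{a''}|$. Both tilings are unions of straight lines, so $m_a=2$. By Lemma~\ref{Lem:size}, $x_a=2$.
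\end{proof}

\subsection{Higher genus}

In higher genus, we measure distances from the geodesic boundary.

\begin{theorem}\label{Thm:genus}
Let $F$ have genus at least two, and let $L$ be a link in $F\times I$ with a cellular, reduced, weakly prime alternating diagram. For every choice of cusps, some meridian has length at most $2\sqrt2$.
\end{theorem}

\begin{proof}
Shrink the cusps so that all meridians have the length $m$ of the shortest one. Let $\Pi$ be the $\Lambda$--invariant lift of the upper boundary. The distance from $H_a$ to $\Pi$ is $\Lambda$--invariant, so it attains a maximum at some arc $a$.

Normalize so that $H_a$ is the region above height one and $\Pi$ is a hemisphere of radius $R\leq1$ centered at $0$. Their distance is $\log(1/R)$. Let $z$ be $z_{a'}$ or $z_{a''}$. The horoball at $z$ has diameter $\delta\leq1$, and its distance from $\Pi$ is
\[
\log\frac{|z|^2-R^2}{R\,\delta}.
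\]
By maximality, $|z|^2\leq R^2+\delta\leq2$. Hence $m=|z_{a'}-z_{a''}|\leq2\sqrt2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Totally geodesic surfaces}
\label{sec:geodesic}

Let $K$ be a hyperbolic knot, and let $S$ be a properly embedded totally geodesic surface in $S^3-K$. We allow $S$ to be disconnected or nonorientable. It meets a small cusp torus in a collection $\partial S$ of parallel Euclidean geodesics. Let $n(S)$ be the geometric intersection number of $\partial S$ with a meridian.

\begin{theorem}\label{Thm:geodesic}
If $K$ is alternating, then $n(S)\leq1$. Thus $\partial S$ either consists of meridians or is a single curve of integral slope.
\end{theorem}

\begin{proof}
Suppose that $n=n(S)\geq2$. The preimage of $S$ in $\HH^3$ is a locally finite family of disjoint planes. Let $T$ be the dual tree, with an edge for each plane and a vertex for each complementary region.

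The planes through a parabolic fixed point are parallel there, and they form the edges of a bi-infinite line in $T$. Let $\ell_a$ be the line for $z_a$. The meridian $\mu_a$ translates $\ell_a$ along itself by $n$ edges.

Two of the planes cannot share two ideal points, since both would contain the geodesic joining those points. So by Lemma~\ref{Lem:essential}, the lines $\ell_a$ and $\ell_{a'}$ have at most one edge in common. The nearest point projection $J'$ of $\ell_{a'}$ to $\ell_a$ is therefore a vertex or a closed edge. The same holds for the projection $J''$ of $\ell_{a''}$. One of $\mu_a^{\pm1}$ takes $J'$ to $J''$. Since $n\geq2$, the sets $J'$ and $J''$ are disjoint.

Fix a vertex $p$ of $T$, and choose the arc $a$ so that $\ell_a$ is as far from $p$ as possible. Let $y$ be the projection of $p$ to $\ell_a$. One of $J'$ and $J''$ does not contain $y$, say $J'$. Every path from $p$ to $\ell_{a'}$ then passes through $y$ and continues along at least one edge of $\ell_a$. Hence $\ell_{a'}$ is farther from $p$ than $\ell_a$, a contradiction.
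\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Right-angled knots}
\label{sec:right}

\begin{definition}
A hyperbolic link is \emph{right-angled} if the complete structure on its complement is obtained by gluing finitely many convex ideal right-angled polyhedra face to face by isometries.
\end{definition}

The polyhedra are not required to be related to any diagram of the link.

\begin{theorem}\label{Thm:rightangled}
No alternating knot is right-angled.
\end{theorem}

We will use the following known examples. The alternating links whose projection graphs are the $1$--skeleta of the octahedron, the cuboctahedron and the icosidodecahedron have $3$, $4$ and $6$ components, respectively. For each of them, realizing the two checkerboard polyhedra as ideal right-angled polyhedra gives the complete structure \cite{AiRe, gan}. The last part of our proof reduces to these three links, as does Gan's classification \cite{gan}.

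Given horocycles at the vertices of an ideal polygon, a \emph{corner} is the length of the horocyclic segment at a vertex. The \emph{length} of a side is the signed distance between the horocycles at its ends.

\begin{lemma}\label{Lem:corner}
If a side of an ideal polygon has length $d$ and the corners at its ends are $s_1$ and $s_2$, then $s_1s_2e^d\geq1$. Equality holds if and only if the polygon is a triangle.
\end{lemma}

\begin{proof}
Let the side join $\infty$ to $0$, with the horocycle at $\infty$ at height one and the polygon on the right. The other neighbor of $\infty$ is $s_1$, and the other neighbor of $0$ is $e^{-d}/s_2$. The second number is at most the first, and they are equal exactly for a triangle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:rightangled}]
Suppose that the alternating knot $K$ is right-angled. Lift the decomposition to a tiling of $\HH^3$. The knot group $\Gamma$ acts freely on the tiles, since it is torsion free. It acts transitively on the ideal vertices, since there is one cusp. Write $\mu_a$ for the meridian fixing an ideal vertex $a$.

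Four tiles meet at each edge, so the plane containing any face is a union of faces. At each ideal vertex, these planes cut a small horosphere into a grid of rectangles.

The faces of one tile can be checkerboard colored black and white. Such a coloring extends uniquely across each face, and the extensions agree around each edge. Since $\HH^3$ is simply connected, we obtain a coloring of all the planes in which intersecting planes have different colors. It is unique up to exchanging the colors.

A meridian translates the grid at its fixed point, so it preserves the colors. Meridians generate $\Gamma$. Hence the black planes and the white planes project to two embedded totally geodesic surfaces $B$ and $W$. By Theorem~\ref{Thm:geodesic}, $n(B)\leq1$ and $n(W)\leq1$. These numbers are not both zero, because $\partial B$ and $\partial W$ are perpendicular.

\emph{Case 1: One of the two numbers is zero.}
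Say $n(B)=1$ and $n(W)=0$. Then each meridian moves every rectangle of its grid to a neighbor across a black side. Let $P$ and $P'$ be tiles that share a black face. For every vertex $a$ of this face, $P'=\mu_a^{\pm1}P$. Since $\Gamma$ acts freely on the tiles, a single parabolic element fixes all the vertices of the face. This is impossible.

\emph{Case 2: Both numbers are one.}
Each meridian now translates its grid along the diagonal of a rectangle. The lines of each color are equally spaced, so all the rectangles are congruent. Thus, for a fixed small cusp, all corners of black faces have one value $s_B$, and all corners of white faces have one value $s_W$.

Fix a tile $P$. At each vertex $a$ of $P$, two opposite edges $aa'$ and $aa''$ pass through the ends of the meridional diagonal. Direct these two edges away from $a$. One of $\mu_a^{\pm1}$ takes $aa'$ to $aa''$, so they have the same length.

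The group $\Gamma$ preserves orientation and colors, and it is transitive on the ideal vertices. So, as seen from outside $P$, all directed edges have their black face on the same side. It follows that each edge of $P$ receives exactly one direction. Declaring the outgoing edges at each vertex to be the understrand makes the $1$--skeleton of $P$ into an alternating diagram of a link $L_P$.

By Euler's formula, $P$ has a triangular face, which we may take to be black. By Lemma~\ref{Lem:corner}, an edge of $P$ has length $-2\log s_B$ if and only if its black face is a triangle. The two outgoing edges at a vertex have equal lengths and lie on the two different black faces there. So if one of these faces is a triangle, then so is the other.

The black faces of $P$ are connected through its vertices. Hence all of them are triangles, and all edges of $P$ have the same length. A polygon is determined by its corners and side lengths, one side at a time, so all white faces have the same number $q$ of sides. Euler's formula gives $q\in\{3,4,5\}$. Therefore $P$ is combinatorially the octahedron, the cuboctahedron or the icosidodecahedron.

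By Andreev's uniqueness theorem \cite{andreev}, $P$ is isometric to the upper checkerboard polyhedron in the complete structure on $S^3-L_P$. Identify the two. The group $\Gamma_P$ of $L_P$ is then a lattice of covolume $2\vol(P)$. Its Wirtinger generator at the vertex $a$ is, up to inversion, a parabolic that fixes $a$ and takes $a'$ to $a''$. There is only one such parabolic, so this generator is $\mu_a^{\pm1}$. Hence $\Gamma_P\subset\Gamma$.

The covolume of $\Gamma$ is at least $\vol(P)$, so $\Gamma_P$ has index at most two in $\Gamma$. Then $S^3-L_P$ has at most two cusps. This is a contradiction, since $L_P$ has at least three components.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
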